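# Ergodic extensions without tightness: a short proof of the Frączek–Ulcigrai theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the main theorems of Frączek and Ulcigrai on typical locally Hamiltonian flows: the deviation spectrum of Birkhoff integrals, and the dichotomy between ergodic and reducible extensions. Their cancellation and tightness estimates are replaced by a pigeonhole argument and Montel's theorem. The argument also proves more. On each minimal component, every $C^1$ observable of mean zero that is non-zero at some saddle defines an ergodic extension.

## 1. Results

Let $M$ be a closed connected surface with a smooth area form $\omega$ and area measure $\mu$. Let $\psi_t$ be the flow of a smooth vector field $X$ such that $\eta=i_X\omega$ is closed and has non-degenerate zeros. "Almost every flow" refers to the Lebesgue measure class on the periods of $\eta$ relative to its zeros (the Katok class).

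Let $N$ be a closed minimal component, $g$ its genus, and $\Sigma$ the set of saddles in $N$. In the *minimal case*, $N=M$ and every non-fixed orbit is dense. This holds for almost every flow in the set $\mathcal U_{min}$ of [FU]. For $f\in C^1(N)$ put
$$B_tf(p)=\int_0^t f(\psi_sp)\,ds,\qquad \Phi^f_t(p,y)=(\psi_tp,\;y+B_tf(p)).$$
The extension $\Phi^f$ preserves $\mu\times\mathrm{Leb}$ on $N\times\mathbb R$. It is *reducible* if $B_tf=U\circ\psi_t-U$ for a continuous function $U$.

For a real function $u(t)$ write
$$\operatorname{ord}u=\limsup_{t\to+\infty}\frac{\log|u(t)|}{\log t}.$$
Call $u$ *equidistributed* if, for all bounded intervals $J_1,J_2$ of positive length,
$$\frac{\mathrm{Leb}\{s\in[0,t]:u(s)\in J_1\}}{\mathrm{Leb}\{s\in[0,t]:u(s)\in J_2\}}\longrightarrow\frac{|J_1|}{|J_2|}.$$

The following results hold for almost every flow and each of its minimal components.

**Theorem 1.** *If $f\in C^1(N)$, $\int_Nf\,d\mu=0$ and $f|_\Sigma\not\equiv0$, then $\Phi^f$ is ergodic.*

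**Theorem 2.** *There are exponents $1=\nu_1>\dots>\nu_g>0$, bounded flow-invariant linear functionals $D_1,\dots,D_g$ on $C^1(N)$, and smooth functions $f_1,\dots,f_g$ and $f_\sigma$ $(\sigma\in\Sigma)$ with the following properties. We have $D_i(f_j)=\delta_{ij}$, and $\ker D_1$ is the space of functions of mean zero. For $f\in C^1(N)$ define $\mathrm{err}$ and $\mathrm{err}_b$ by*
$$B_tf=\sum_{i=1}^gD_i(f)\,B_tf_i+\mathrm{err}(t),\qquad \mathrm{err}(t)=\sum_{\sigma\in\Sigma}f(\sigma)\,B_tf_\sigma+\mathrm{err}_b(t).$$
*Then:*

*(a) $\operatorname{ord}\|B_tf_i\|_\infty=\nu_i$.*

*(b) $\operatorname{ord}\|\mathrm{err}_b(t)\|_\infty\le0$.*

*(c) Let $u(t)=B_tf_\sigma$, or let $u(t)=\mathrm{err}(t)$ with $f|_\Sigma\not\equiv0$. Then $\operatorname{ord}\|u(t)\|_{L^q}=0$ for $1\le q<\infty$. For almost every $p$, the function $t\mapsto u(t)(p)$ has order $0$ and is equidistributed.*

*(d) In the minimal case, if $f\in C^{2+\epsilon}(M)$ for some $\epsilon>0$, then $\mathrm{err}_b(t)=U\circ\psi_t-U$ with $U\in C(M)$. In particular $\mathrm{err}_b$ is uniformly bounded.*

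**Corollary 3.** *In the minimal case let $K=\{f\in C^{2+\epsilon}(M):D_1(f)=\dots=D_g(f)=0\}$, a closed subspace of codimension $g$. For $f\in K$, the extension $\Phi^f$ is ergodic if $f|_\Sigma\not\equiv0$, and reducible otherwise.*

The corollary is immediate from Theorem 1 and Theorem 2(d).

### Previous results

The deviation spectrum is due to Zorich [Z2] for cohomology classes. Forni [Fo] and Bufetov [Bu] treated observables vanishing at the saddles.

Frączek and Ulcigrai [FU, Theorems 1.2–1.4] proved Corollary 3. They also proved Theorem 2 for $f\in C^{2+\epsilon}$, with equidistribution only in the minimal case. They had earlier obtained the dichotomy for self-similar flows [FU0]. Frączek and Kim [FK] extended the method of [FU] to degenerate saddles.

Ergodicity is also known for a logarithmic cocycle over almost every rotation [FL], and for antisymmetric cocycles over symmetric interval exchanges [BTU, BFT]. Berk, Frączek and Trujillo [BFT] conjectured ergodicity on all minimal components when all $D_i(f)$ vanish and $f|_\Sigma\not\equiv 0$. In the presence of saddle loops they proved it for flows of hyperelliptic type with one saddle. We know of no proof of the theorems of [FU] independent of its method.

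### What is new

The proof in [FU] builds correction operators under special Diophantine conditions. It combines them with the cancellation theorem of [Ul] to make Birkhoff sums tight on rigid towers, and reruns the correction procedure to obtain reducibility. We use none of these results.

* For **ergodicity** we need only one point with a bounded Birkhoff sum, at infinitely many well-behaved scales. The pigeonhole principle supplies it.
* For **deviations** we follow a single vector of Birkhoff sums in $\mathbb R^d$.
* For **reducibility** we write $f=\beta(X)$ for a 1-form $\beta$ and apply Stokes' theorem.

To our knowledge Theorem 1 is new. It replaces the $g$ conditions of [FU] by the single necessary condition $\int f=0$, lowers the regularity to $C^1$, and allows saddle loops. In particular it proves the conjecture of [BFT] for non-degenerate saddles.

Several ideas are borrowed. The decomposition of orbits is Zorich's [Z2]. Lemma 5 is the linear algebra underlying [Fo, MMY, Bu, FU], and the functions $f_i,f_\sigma$ are chosen as in [FU]. The estimates behind Lemmas 4 and 6 go back to Kochergin and Arnold. Combining recurrence, density points and Ratner-type shearing of nearby orbits follows the spirit of Chaika and Robertson [CR]; see also [ABT]. Section 5 ends with a Gottschalk–Hedlund argument, as in [MMY].

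## 2. Preliminaries

### 2.1. The section

We discard the null set of flows for which $\eta$ vanishes on a non-zero integral homology class relative to the fixed points. In particular:

**(P)** The integral of $\eta$ along a path joining two distinct saddles is non-zero.

We use the standard special flow representation ([Z3], [Ra, §§2–3], [Yo]). The interior of $N$ contains a compact arc $I$ transverse to $X$, with a coordinate $x$ such that $\eta|_I=dx$. Its first return map $T$ is an irreducible exchange of $d$ intervals $I_\alpha$, of genus $g$. Any property of almost every interval exchange holds for $T$, for almost every flow. The return time $r$ satisfies $r_0:=\inf r>0$. The *return arcs* $\{\psi_sx:0\le s<r(x)\}$ fill $N$ up to a null set, and $\mu=dx\,ds$.

Scale $\omega$ so that $|I|=1$. We take the $I_\alpha$ open and write $E$ for the set of their endpoints.

Let $\gamma_\alpha$ be a return arc from $I_\alpha$, closed up along $I$. The image $H\subset\mathbb R^d$ of the intersection matrix of these loops has dimension $2g$ [Yo]. By Poincaré duality, each $h\in H$ is the period vector $(\int_{\gamma_\alpha}\beta)_\alpha$ of a smooth closed 1-form $\beta$ on $M$. In the minimal case, comparing dimensions shows that every closed 1-form has its period vector in $H$.

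### 2.2. Renormalization

Almost every $T$ is minimal and ergodic [Ma, Ve]. Accelerated Rauzy–Veech induction gives intervals $I=I_0\supset I_1\supset\cdots$ of lengths $\ell_k$. The return map to $I_k$ exchanges $d$ open intervals $I_{k,\alpha}$, with lengths $\lambda_k=(\lambda_{k,\alpha})_\alpha$ and return times $\tau_{k,\alpha}$.

The *$k$-floors* $T^iI_{k,\alpha}$, $0\le i<\tau_{k,\alpha}$, partition $I$ up to finitely many points and refine the $(k-1)$-floors. A *$k$-column of type $\alpha$* is an orbit segment $x,\dots,T^{\tau_{k,\alpha}-1}x$ with $x\in I_{k,\alpha}$. A $(k+1)$-column of type $\alpha$ is a concatenation of $k$-columns, $(Z_k)_{\alpha\alpha'}$ of them of type $\alpha'$. Put $Q_k=Z_{k-1}\cdots Z_0$.

A point is *regular* if its full orbit avoids the endpoints of all floors. This excludes only countably many points. We use the sup norm on $\mathbb R^d$ and the associated matrix norm.

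For almost every $T$ the acceleration can be chosen so that the following hold.

**(R1)** $Z_k\in SL_d(\mathbb Z)$ has positive entries, $\|Z_k\|=e^{o(k)}$, and $\ell_k=e^{-\theta_1k+o(k)}$.

**(R2)** There is a basis $h_1,\dots,h_d$ of $\mathbb R^d$ with $\|Q_kh_i\|=e^{\theta_ik+o(k)}$. The vectors $h_1,\dots,h_{2g}$ span $H$, and their exponents are $\theta_1>\dots>\theta_g>-\theta_g>\dots>-\theta_1$. For $i>2g$, $\theta_i=0$.

**(R3)** Put $t_k=2/\ell_{k+1}$. For each $\varepsilon>0$ there is a compact set $\mathcal K\subset(0,\infty)^d$ of vectors with rationally independent entries, with the following property. Call $k\ge2$ *good* if $\lambda_{k-1}/\ell_{k+2}$ and $\lambda_k/\ell_{k+2}$ lie in $\mathcal K$. Then for all large $m$,
$$\prod_{k<m,\ k\text{ not good}}\lceil t_{k+1}/t_k\rceil\le e^{\varepsilon m}.$$

These are routine consequences of classical theorems. Zorich's acceleration has an ergodic absolutely continuous invariant probability measure for which the cocycle is log-integrable [Z1]. Induce it on a cylinder all of whose return matrices are positive (as in [AGY]), and start late enough that $Z_0$ is positive. The theorems of Birkhoff and Oseledets give (R1) and (R2). The symmetry of the spectrum and the zero exponents are in [Z1], the inequality $\theta_g>0$ is in [Fo], and simplicity is in [AV].

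For (R3), note that $\lceil t_{k+1}/t_k\rceil\le\|Z_{k+1}\|$, and that the length vectors almost surely have rationally independent entries. By inner regularity, choose $\mathcal K$ so that the integral of $\log\|Z_{k+1}\|$ over the event "$k$ is not good" is less than $\varepsilon$. Then apply Birkhoff's theorem.

Positivity of the $Z_k$ and the identity $\sum_\alpha\tau_{k,\alpha}\lambda_{k,\alpha}=1$ give, for $k\geq 1$,
$$\lambda_{k,\alpha}\ge\ell_{k+1},\qquad 1/\ell_{k-1}\le\tau_{k,\alpha}\le1/\ell_{k+1}.\tag{1}$$

Any finite regular orbit segment is the disjoint union of the maximal columns it contains. **At most $2\|Z_k\|$ of these have level $k$**, because each such column lies in a $(k+1)$-column containing an end of the segment.

### 2.3. Passing a saddle

Put
$$\varphi_f(x)=B_{r(x)}f(x),\qquad S_n\varphi=\sum_{0\le i<n}\varphi\circ T^i,\qquad \Lambda(x)=1+|\log\operatorname{dist}(x,E)|.$$

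Near a saddle choose Morse coordinates in which
$$\eta=d(\xi\zeta),\qquad \omega=V\,d\xi\wedge d\zeta\ \ (V>0),\qquad X=V^{-1}(\xi\partial_\xi-\zeta\partial_\zeta).$$
Along orbits $dt=V\,d\xi/\xi=-V\,d\zeta/\zeta$. If $f$ vanishes at the saddle, then $|f|\le C\|f\|_{C^1}(|\xi|+|\zeta|)$. Hence
$$\int|f|\,dt\le Cb\,\|f\|_{C^1}\quad\text{along any orbit arc in }[-b,b]^2.\tag{2}$$

**Lemma 4.** *For $f\in C^1(N)$ and $x\in I_\alpha$,*
$$\varphi_f'(x)=-\sum_{a\in\partial I_\alpha}\frac{c_{\alpha,a}}{x-a}+w(x),\qquad |w(x)|\le C\|f\|_{C^1}\operatorname{dist}(x,E)^{-1/2}.$$
*For each pair $(\alpha,a)$, either $c_{\alpha,a}=0$ for all $f$, or the forward orbit of $a$ tends to a saddle $\sigma$ and $c_{\alpha,a}$ is a fixed positive multiple of $f(\sigma)$. Every $\sigma\in\Sigma$ occurs in this way.*

*Proof.* As $x\to a$ in $I_\alpha$, the return arc converges either to an orbit arc or to a finite chain of separatrices. By (P), such a chain contains only one saddle $\sigma$, possibly several times. Every $\sigma\in\Sigma$ lies on one of these chains, since the return arcs are dense in $N$.

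The parts of the arc outside a box $[-b,b]^2$ around $\sigma$ contribute a function with $C^1$ norm $O(\|f\|_{C^1})$ near $a$. Each passage through the box has $|\xi\zeta|=s:=|x-a|$. Put $\tilde f=Vf$. A passage through, say, the first quadrant contributes
$$\int_{\sqrt s}^b\big[\tilde f(\xi,s/\xi)+\tilde f(s/\xi,\xi)\big]\frac{d\xi}\xi .$$
Its derivative in $s$ is
$$-\frac{\tilde f(\sqrt s,\sqrt s)}s+O\Big(\|f\|_{C^1}\int_{\sqrt s}^b\frac{d\xi}{\xi^2}\Big)=-\frac{V(\sigma)f(\sigma)}s+O\big(\|f\|_{C^1}s^{-1/2}\big).\qquad\square$$

Taking $f=1$ gives $r\le C\Lambda$. Together with (2), this yields
$$\varphi_{|f|}\le C\|f\|_{C^1}\Lambda\ \text{ always},\qquad \varphi_{|f|}\le C\|f\|_{C^1}\ \text{ if }f|_\Sigma=0.\tag{3}$$

## 3. Deviations

Since $\det Q_k=1$ and $\sum_i\theta_i=0$, Cramer's rule gives
$$v=\sum_ib_i\,Q_kh_i\quad\Longrightarrow\quad|b_i|\le C\|v\|\prod_{j\ne i}\|Q_kh_j\|=e^{-\theta_ik+o(k)}\|v\|.\tag{4}$$

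**Lemma 5.** *Let $\chi\in\mathbb R$, and let $v_k=\sum_ia_{k,i}Q_kh_i$ satisfy $\|v_{k+1}-Z_kv_k\|\le e^{\chi k+o(k)}$. Then $a_i=\lim_ka_{k,i}$ exists whenever $\theta_i>\chi$, and*
$$\Big\|v_k-\sum_{\theta_i>\chi}a_i\,Q_kh_i\Big\|\le e^{\chi k+o(k)}.$$
*The bounds on $|a_i|$ and on the error depend only on the assumed bound and on a bound for $\|v_0\|$.*

*Proof.* By (4), $|a_{j+1,i}-a_{j,i}|\le e^{(\chi-\theta_i)j+o(j)}$. Sum over $j\ge k$ if $\theta_i>\chi$, and over $j<k$ otherwise. Then multiply by $\|Q_kh_i\|$. $\square$

**Lemma 6.** *Let $\|f\|_{C^1}\le1$. The sums of $\varphi_f$ over two $k$-columns of the same type differ by at most $C(k+1)+4d\max|\varphi_f|$, where the maximum is over the two columns.*

*Proof.* The floors visited are disjoint intervals of a common length $\lambda=e^{-\theta_1k+o(k)}$. For each $j\ge0$, at most $2d$ of them have distance from $E$ in $[j\lambda,(j+1)\lambda)$. Those with $j=0$ contribute at most $4d\max|\varphi_f|$. For $1\le j\le1/\lambda$, Lemma 4 bounds the oscillation of $\varphi_f$ on such a floor by $C/j$. Sum over $j$. $\square$

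Let $v_k(f)\in\mathbb R^d$ list the sums of $\varphi_f$ over the $k$-columns that start at the midpoints of the $I_{k,\alpha}$. On midpoint columns of levels $k$ and $k+1$ we have $\Lambda\le C(k+1)$. So (3) and Lemma 6 give
$$\|v_{k+1}(f)-Z_kv_k(f)\|\le C(k+1)\|Z_k\|\,\|f\|_{C^1}=e^{o(k)}\|f\|_{C^1}.$$
Apply Lemma 5 with $\chi=0$, and **define** $D_i(f)=a_i$ for $i\le g$. These functionals are linear and bounded on $C^1(N)$, and
$$\Big\|v_k(f)-\sum_{i\le g}D_i(f)\,Q_kh_i\Big\|\le e^{o(k)}\|f\|_{C^1}.\tag{5}$$
Put $\nu_i=\theta_i/\theta_1$ for $i\le g$, and $\nu_{g+1}=0$.

**Proposition 7.** *Let $1\le j\le g+1$ and $\nu>\nu_j$, and suppose $D_i(f)=0$ for all $i<j$. Then for $t\ge1$:*

*(i) $S_n\varphi_f(x)=O(n^\nu)$ for almost every $x$, and $B_tf(p)=O(t^\nu)$ for almost every $p$;*

*(ii) $\|B_tf\|_{L^q}\le C_{q,\nu}\,t^\nu\|f\|_{C^1}$ for $1\le q<\infty$;*

*(iii) if $f|_\Sigma=0$, then $\|B_tf\|_\infty\le C_\nu\, t^\nu\|f\|_{C^1}$.*

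*Conversely, for any $f\in C^1(N)$ and $i\le g$:*

*(iv) if $D_i(f)\ne0$, then $\operatorname{ord}\|B_tf\|_\infty\ge\nu_i$.*

*Proof.* Let $\|f\|_{C^1}\le1$ and $\nu_j<\nu'<\nu$. Split a regular orbit segment of length $n$ into maximal columns. There are at most $2\|Z_k\|=e^{o(k)}$ of level $k$. By (1), only levels with $\theta_1k\le(1+o(1))\log n$ occur. Compare each column with a midpoint column using Lemma 6, and apply (5). This gives
$$|S_n\varphi_f(x)|\le Cn^{\nu'}\Big(1+\max_{i<n}|\varphi_f(T^ix)|\Big).\tag{6}$$
A flow segment of duration $t$ consists of $O(t)$ return arcs, at most two of them incomplete. So (3) and (6) give (iii).

Extend $\Lambda$ to $N$ by making it constant on return arcs. Then $\int\Lambda^q\,d\mu=\int\Lambda^qr\,dx<\infty$ for all $q$. Each return arc lasts at least $r_0$, so (3) and (6) give
$$|B_tf(p)|\le Ct^{\nu'}\max_{0\le m\le t/r_0+1}\Lambda(\psi_{mr_0}p).$$
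The $q$-th power of this maximum is at most a Birkhoff sum of $\Lambda^q$. Hence the maximum is $O(t^{1/q})$, both in $L^q$ and almost everywhere. The same reasoning applies to the maximum in (6). Taking $q$ large proves (i) and (ii).

If $D_i(f)\neq0$, then (4) gives $\|v_k(f)\|\ge e^{\theta_ik-o(k)}$. Each entry of $v_k(f)$ is a value of the continuous function $B_sf$, at a time $s$ with $r_0\tau_{k,\alpha}\le s\le C(k+1)\tau_{k,\alpha}$. Thus $s=e^{\theta_1k+o(k)}$, which proves (iv). $\square$

By (ii), $D_1(f)=0$ implies $\int_Nf\,d\mu=0$. Since $\ker D_1$ has codimension at most one, it follows that
$$D_1(f)=0\iff\int_Nf\,d\mu=0.\tag{7}$$

## 4. Proof of Theorem 1

Let $f$ be as in Theorem 1 and put $\varphi=\varphi_f$. The flow $\Phi^f$ is a special flow over
$$T_\varphi(x,y)=(Tx,\;y+\varphi(x)),$$
so it suffices to prove that $T_\varphi$ is ergodic.

Fix $\nu\in(\nu_2,1)$. By (7) and Proposition 7, $S_n\varphi(x)=O(n^\nu)$ for almost every $x$. This is all we need from Section 3. Define good levels by (R3) with $\varepsilon=(1-\nu)\theta_1/2$.

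### 4.1. Returns at good levels

**Lemma 8.** *Let $A\subset I$ have positive measure and let $k_0\ge2$. There exist a good $k\ge k_0$, an integer $n\in[t_k,t_{k+1})$ and a regular $x\in A$ such that $T^nx\in A$ and $|S_n\varphi(x)|\le1$.*

*Proof.* Choose a regular point $x_0$ that visits $A$ with positive frequency and satisfies $S_n\varphi(x_0)=O(n^\nu)$. Let $m$ be large. By the pigeonhole principle there is a set $\mathcal T\subset[0,t_m)$ of times of visits to $A$, at which the sums $S_n\varphi(x_0)$ lie in a common unit interval, with
$$\#\mathcal T\ge c\,t_m^{1-\nu}=e^{2\varepsilon m+o(m)}.$$
It suffices to find two elements of $\mathcal T$ whose difference lies in $[t_k,t_{k+1})$ for a good $k\ge k_0$.

Suppose there are none. Let $\kappa_k$ be the largest number of elements of $\mathcal T$ in a half-open interval of length $t_k$. Always $\kappa_{k+1}\le\lceil t_{k+1}/t_k\rceil\kappa_k$. For good $k\ge k_0$, a subset of $\mathcal T$ of diameter less than $t_{k+1}$ has diameter less than $t_k$, so $\kappa_{k+1}=\kappa_k$. By (R3),
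$$\#\mathcal T=\kappa_m\le\lceil t_{k_0}\rceil e^{\varepsilon m},$$
which is a contradiction for large $m$. $\square$

### 4.2. Shearing at good levels

**Lemma 9.** *Let $k$ be good, $\ell=\ell_k$, $n\in[t_k,t_{k+1})$, and let $x$ be regular. Consider the segment $x,\dots,T^{n-1}x$ and the set $P=\{a-T^ix:a\in E,\ 0\le i<n\}$. The following hold with constants independent of $k,n,x$.*

*(i) $n\ell=O(1)$, and each interval of length $\ell$ contains $O(1)$ points of the segment.*

*(ii) The segment visits each $I_\alpha$ within $O(\ell)$ of each of its endpoints.*

*(iii) For each $R$ there is $\delta>0$ such that distinct elements of $P\cap[-R\ell,R\ell]$ are at least $\delta\ell$ apart.*

*Proof.* Since $k$ is good, all $\lambda_{k,\alpha}$ and $\ell_{k-1},\dots,\ell_{k+2}$ are comparable to $\ell$. By (1), the segment meets $O(1)$ $k$-columns, so it visits each $k$-floor $O(1)$ times. This gives (i).

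Since $n\ge2\max_\alpha\tau_{k,\alpha}$, the segment contains a whole $k$-column. As $Z_{k-1}$ is positive, it visits every $(k-1)$-floor. This gives (ii).

For (iii), write $y\equiv y'$ if $y-y'$ is an integer combination of the $\lambda_{k,\alpha}$ with coefficients $O_R(1)$. Let $\hat y$ be the left endpoint of the $k$-floor containing $y$. The offset $y-\hat y$ is constant along a $k$-column. Between consecutive columns it changes by an amount $\equiv0$, because the return map to $I_k$ exchanges intervals of lengths $\lambda_{k,\alpha}$. Hence $T^ix-\widehat{T^ix}\equiv x-\hat x$ for $i<n$.

If $a\in E$ and $|a-T^ix|\le R\ell$, the interval between $a$ and $\widehat{T^ix}$ consists of $O_R(1)$ whole $k$-floors. Therefore $a-T^ix\equiv\hat x-x$. So the difference of two elements of $P\cap[-R\ell,R\ell]$ is $\langle m,\lambda_k\rangle$, with $m$ in a fixed finite subset of $\mathbb Z^d$. For each $m\neq0$, the function $|\langle m,\cdot\rangle|$ has a positive minimum on $\mathcal K$. This gives (iii). $\square$

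**Lemma 10.** *Let $k_j\to\infty$ be good, let $n_j\in[t_{k_j},t_{k_j+1})$, and let the $x_j$ be regular. Along a subsequence there are non-zero reals $s_j\to0$ such that $T^{n_j}$ is a translation on the interval between $x_j$ and $x_j+s_j$, and*
$$S_{n_j}\varphi(x_j+s_jz)-S_{n_j}\varphi(x_j)$$
*converges uniformly for $z\in[0,1]$ to a non-constant continuous function.*

*Proof.* We omit the index $j$ and pass to subsequences freely. All constants are independent of $j$.

*Step 1: poles.* Consider the pairs $(i,a)$ where $0\le i<n$, $a$ is an endpoint of the interval $I_\alpha$ containing $T^ix$, and $c_{\alpha,a}\ne0$. Each such pair defines a *pole* at $p=a-T^ix\ne0$, with weight $c_p=c_{\alpha,a}$. Poles are counted with multiplicity.

Poles at the same position have weights of the same sign. Indeed, suppose $a-T^ix=a'-T^{i'}x$, and let $\sigma,\sigma'$ be the corresponding saddles. Go from $\sigma$ to $a$ along a separatrix, then to $T^ix$ along $I$, to $T^{i'}x$ along the orbit, to $a'$ along $I$, and to $\sigma'$ along a separatrix. The integral of $\eta$ on this path is zero. So $\sigma=\sigma'$ by (P), and both weights have the sign of $f(\sigma)$.

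Since $f|_\Sigma\not\equiv0$, some $c_{\alpha,a}$ is non-zero. By Lemma 9(ii), poles exist, and a pole $p_*$ nearest to $0$ satisfies $\rho:=|p_*|=O(\ell)$. Lemma 9(i) and (iii) now give a constant $\delta\in(0,1)$ with these properties:

* all $|p/\rho|\ge1$, and each unit interval contains $O(1)$ of the numbers $p/\rho$;
* $|p-p_*|\ge\delta\rho$ for every pole not located at $p_*$;
* $P$ has at most one element in $[-\delta\rho,\delta\rho]$.

As $0\notin P$, one half of the last interval misses $P$. Say it is $[0,\delta\rho]$; the other case is symmetric. Then $T^i$ is a translation on $[x,x+\delta\rho]$ for all $i\le n$. For $z\in[0,\delta]$, Lemma 4 gives
$$S_n\varphi(x+\rho z)-S_n\varphi(x)=-\sum_pc_p\log\Big(1-\frac{\rho z}p\Big)+\mathcal R(z),\tag{8}$$
where
$$\mathcal R(z)=\sum_{i<n}\int_0^{\rho z}w(T^ix+s)\,ds .$$

*Step 2: the logarithmic part stays non-linear.* Its second derivative is
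$$W(z)=\sum_p\frac{c_p}{(z-p/\rho)^2}.$$
These functions are locally bounded, uniformly in $j$, on the connected domain $\mathbb C\setminus\{t\in\mathbb R:|t|\ge1\}$. By Montel's theorem we may assume that they converge locally uniformly to a holomorphic function $W_\infty$. We may also assume that $p_*/\rho=\pm1$ is constant.

The weights at $p_*$ do not cancel, and the other poles are separated from $p_*$. So there are constants $c,C>0$ with
$$|W(p_*/\rho+\mathrm iy)|\ge cy^{-2}-C\qquad(y>0).$$
Hence $W_\infty\not\equiv0$. By analyticity, $W_\infty$ does not vanish identically on $[0,\delta]$.

*Step 3: the remainder becomes linear.* We claim that
$$\sup_{z\in[0,\delta]}|\mathcal R(z)-z\mathcal R(\delta)/\delta|\longrightarrow0.$$
The left side is a seminorm in $w$. It is at most $C\|w\|_{L^1}$, because the intervals $T^ix+[0,\delta\rho]$ have bounded overlap by Lemma 9(i). If $w$ is replaced by a uniformly continuous function it tends to $0$, because $n\rho=O(1)$ and $\rho\to0$. Such functions are dense in $L^1$, and $w\in L^1$, so the claim follows.

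*Step 4.* By Steps 2 and 3, the function (8) equals $b_jz+\Psi_0(z)+o(1)$ uniformly on $[0,\delta]$, where $b_j\in\mathbb R$, $\Psi_0(0)=0$ and $\Psi_0''=W_\infty$.

If $b_j$ has a convergent subsequence, take $s_j=\delta\rho_j$. The limit is then not even affine. If $|b_j|\to\infty$, take $s_j=\rho_j/|b_j|$. The limit is then $\pm z$. $\square$

### 4.3. Invariant functions are constant

Let $F$ be a bounded measurable $T_\varphi$-invariant function. Convolution in $y$ with an approximate identity preserves invariance, so we may assume that each $F_x=F(x,\cdot)$ is continuous. For almost every $x$,
$$F_{T^nx}\big(y+S_n\varphi(x)\big)=F_x(y)\qquad\text{for all }n\ge0,\ y\in\mathbb R.\tag{9}$$
The set of $x$ for which $F_x$ is constant is $T$-invariant. If it has full measure, then $F$ is constant by ergodicity of $T$. Suppose instead that it is null.

Give $C(\mathbb R)$ the topology of locally uniform convergence. By Lusin's theorem there is a compact set $A_0$ of positive measure on which (9) holds, $F_x$ is non-constant, and $x\mapsto F_x$ is continuous. By the theorems of Lebesgue and Egorov there is a set $A\subset A_0$ of positive measure such that
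$$\mathrm{Leb}([x-s,x+s]\setminus A_0)=o(s)\quad\text{as }s\downarrow0,\text{ uniformly in }x\in A.\tag{10}$$

Apply Lemma 8 to $A$ with $k_0\to\infty$, and then apply Lemma 10. We obtain $x_j\in A$, $x_j'=T^{n_j}x_j\in A$ and $s_j\to0$. Since $|S_{n_j}\varphi(x_j)|\le1$, we may assume that
$$x_j\to x\in A_0,\qquad x'_j\to x'\in A_0,\qquad S_{n_j}\varphi(x_j+s_jz)\to\Psi(z),$$
where $\Psi$ is continuous and non-constant on $[0,1]$.

By (10), the set of $z\in[0,1]$ for which both $x_j+s_jz$ and $x_j'+s_jz$ lie in $A_0$ has measure tending to $1$. So almost every $z$ has this property for infinitely many $j$. Apply (9) at $x_j+s_jz$ with $n=n_j$, and pass to the limit along those $j$:
$$F_{x'}(y+\Psi(z))=F_x(y)\qquad\text{for all }y.$$
By continuity this holds for every $z\in[0,1]$. Thus $F_{x'}$ is constant on every translate of the non-degenerate interval $\Psi([0,1])$, and so it is constant. This contradicts $x'\in A_0$ and proves Theorem 1. $\blacksquare$

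## 5. Reducibility

**Proposition 11.** *In the minimal case, let $f\in C^{2+\epsilon}(M)$ satisfy $f|_\Sigma=0$ and $D_1(f)=\dots=D_g(f)=0$. Then $B_tf=U\circ\psi_t-U$ for some $U\in C(M)$.*

*Proof.* We may assume $\epsilon<1$. Write $v_k=v_k(f)$.

*Step 1: a 1-form.* There is a $C^{1+\epsilon}$ form $\beta$ on $M$ with $\beta(X)=f$ whose restriction to $I$ is zero. Near a saddle, write $Vf=\xi F_1+\zeta F_2$ with $F_1,F_2\in C^{1+\epsilon}$ (Hadamard's lemma), and take $F_1\,d\xi-F_2\,d\zeta$. In a flow box take $f\,dt$. Glue these with a partition of unity, using near $I$ a single flow box in which $t=0$ on $I$.

Write $d\beta=G\omega$. Then $G\in C^\epsilon$ has mean zero. For $0<s\le1$ it is uniformly within $Cs^\epsilon$ of a mean-zero function of $C^1$ norm at most $C/s$. Fix $\nu\in(\nu_2,1)$. By (7) and Proposition 7(ii),
$$\|B_tG\|_{L^1}\le C(ts^\epsilon+t^\nu/s).$$
Taking $s=t^{-(1-\nu)/2}$ gives $\|B_tG\|_{L^1}\le Ct^{1-\delta_0}$ for some $\delta_0>0$.

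*Step 2: strips.* A *$k$-strip* is the set $\Pi$ swept out by a subinterval of some $I_{k,\alpha}$ until its first return to $I_k$. It satisfies $\mu(\Pi\,\triangle\,\psi_s\Pi)\le2s\ell_k$. Averaging over $s\in[0,t]$ with $t=\ell_k^{-1/2}$ gives
$$\Big|\int_\Pi G\,d\mu\Big|\le t^{-1}\|B_tG\|_{L^1}+t\ell_k\|G\|_\infty\le Ce^{-\delta k}\tag{11}$$
for some $\delta\in(0,\theta_g)$. By Stokes' theorem, the sums of $\varphi_f$ over two $k$-columns of the same type differ by at most $Ce^{-\delta k}$. In particular
$$\|v_{k+1}-Z_kv_k\|\le e^{-\delta k+o(k)}.\tag{12}$$

*Step 3: $\operatorname{dist}(v_k,Q_kH)\le Ce^{-\delta k}$.* Let $\gamma_{k,\alpha}$ be the orbit arc from the midpoint of $I_{k,\alpha}$ to its first return to $I_k$, closed up along $I_k$. The integrals of $\beta$ over these loops form the vector $v_k$. Those of a closed form with period vector $h\in H$ form the vector $Q_kh$.

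Let $m\in\mathbb R^d$ be orthogonal to $Q_kH$, with $\sum|m_\alpha|\le1$. By duality it suffices to show $|\langle m,v_k\rangle|\le Ce^{-\delta k}$. Every closed form vanishes on the cycle $\gamma=\sum m_\alpha\gamma_{k,\alpha}$, so $\gamma$ is null-homologous. It is carried by the graph $\overline{I_k}\cup\bigcup_\alpha\gamma_{k,\alpha}$, with weight at most $1$ in absolute value on each edge.

Call the components of the complement of this graph *faces*. Up to null sets, each face is a union of some of the $2d$ strips over the halves of the $I_{k,\alpha}$. Since $\gamma$ is null-homologous, $\gamma=\sum_{\mathcal F}b_{\mathcal F}\,\partial\mathcal F$, a sum over the faces. Coefficients of adjacent faces differ by at most $1$. After subtracting a common constant, $|b_{\mathcal F}|\le2d$. Stokes' theorem and (11) give
$$|\langle m,v_k\rangle|=\Big|\sum_{\mathcal F}b_{\mathcal F}\int_{\mathcal F}G\,d\mu\Big|\le Ce^{-\delta k}.$$

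*Step 4: decay.* Write $v_k=\sum_ia_{k,i}Q_kh_i$. For $i\le g$ we have $a_{k,i}\to D_i(f)=0$. For $i>2g$, Step 3 and (4) give $a_{k,i}\to0$. These are all the indices with $\theta_i>-\delta$. So (12) and Lemma 5 give $\|v_k\|\le e^{-\delta k+o(k)}$. By Step 2, the same bound holds for the sum over any $k$-column.

If $x$ is regular and $x,T^nx\in I_k$, the segment $x,\dots,T^{n-1}x$ splits into maximal columns of levels at least $k$. Hence
$$|S_n\varphi_f(x)|\le\sum_{j\ge k}2\|Z_j\|e^{-\delta j+o(j)}=:\varepsilon_k,\qquad\varepsilon_k\to0.\tag{13}$$

*Step 5: the function $U$.* Fix a regular $x_0$, and define $U(\psi_tx_0)=B_tf(x_0)$ on its dense orbit. For $p\in M$ let $\operatorname{osc}(p)$ be the infimum, over neighbourhoods of $p$, of the oscillation of $U$ there.

Since $U\circ\psi_t-U=B_tf$ and $B_tf$ is continuous on $M$, the function $\operatorname{osc}$ is flow-invariant. By (13), it is at most $\varepsilon_k$ at interior points of $I_k$. Every non-fixed orbit crosses the interior of every $I_k$, so $\operatorname{osc}=0$ on $M\setminus\Sigma$. Thus $U$ extends continuously to $M\setminus\Sigma$, and the extension satisfies $U\circ\psi_t-U=B_tf$.

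Finally, consider a box $[-b,b]^2$ at a saddle. By (2), $U$ varies by $O(b)$ along each orbit arc in the box. Any two adjacent points among $(\pm b,0),(0,\pm b)$ are limits of the two ends of such arcs. So the values of $U$ at these four points differ by $O(b)$. Every non-fixed point sufficiently near the saddle lies on such an arc passing as near as we like to one of the four points. Hence the oscillation of $U$ at the saddle is $O(b)$. Letting $b\to0$ shows that $U$ extends continuously to $M$. $\square$

## 6. Proof of Theorem 2

The functionals $D_i$ were defined in Section 3, and (7) identifies $\ker D_1$. The function $f\circ\psi_s-f$ has uniformly bounded Birkhoff integrals. By Proposition 7(iv), all $D_i$ vanish on it, so the $D_i$ are flow-invariant.

For $i\le g$ choose a smooth closed form $\beta_i$ with period vector $h_i$. After subtracting an exact form, it vanishes near $I$. Put $f_i=\beta_i(X)$. Then $f_i|_\Sigma=0$, and $\varphi_{f_i}=(h_i)_\alpha$ on $I_\alpha$. Hence $v_k(f_i)=Q_kh_i$ and $D_j(f_i)=\delta_{ij}$. Proposition 7(iii) and (iv) give (a).

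For $\sigma\in\Sigma$ take a smooth function equal to $1$ at $\sigma$ and to $0$ at the other saddles. Subtract a combination of the $f_i$ so that all $D_i$ vanish on it, and call the result $f_\sigma$. Put
$$f^\circ=f-\sum_iD_i(f)f_i,\qquad f^\flat=f^\circ-\sum_\sigma f(\sigma)f_\sigma .$$
Then $\mathrm{err}(t)=B_tf^\circ$ and $\mathrm{err}_b(t)=B_tf^\flat$. All $D_i$ vanish on $f^\circ$ and on $f^\flat$. Moreover $f^\circ|_\Sigma=f|_\Sigma$ and $f^\flat|_\Sigma=0$. So Proposition 7(iii) gives (b), and Proposition 11 gives (d).

In (c) we have $u(t)=B_tF$, where all $D_i(F)$ vanish and $F|_\Sigma\not\equiv0$. By Proposition 7(i) and (ii), both orders are at most $0$. Choose $s>0$ with $B_sF\not\equiv0$. The identity
$$B_{t+s}F-B_tF=(B_sF)\circ\psi_t$$
shows that $B_tF$ tends to $0$ neither in $L^q$ nor at any point with dense forward orbit. So both orders equal $0$.

By (7) and Theorem 1, $\Phi^F$ is ergodic. It is conservative by Atkinson's theorem, which says that integrable mean-zero cocycles over an ergodic base are recurrent [At]. Apply Hopf's ratio ergodic theorem to the sets $N\times J$ with $J$ a rational interval. By monotone approximation, for almost every $(p,y)$ the ratio limit holds for all bounded intervals at once. Translating the intervals by $y$ shows that $t\mapsto B_tF(p)$ is equidistributed for almost every $p$. $\blacksquare$
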